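\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{An upper bound on the correlation length\\ of random interlacements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the correlation length of the vacant set of random interlacements on $\Z^d$, $d\ge3$, on both sides of the critical level $u_*$. If $|u-u_*|\ge\eps$, the vacant set shows its subcritical or supercritical behavior at all scales beyond $\exp(C\eps^{-1}\log^2\eps^{-1})$. To our knowledge, the literature contains no earlier bound on this scale. As an application, random walk fragments the torus $(\Z/N\Z)^d$ within a window of relative width $O((\log\log N)^2/\log N)$. The argument does not use the sharpness theorem of Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira, and it includes a short new proof that $u_*=u_{**}$.

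The main step concerns models of finite range. We show that if such a model is not subcritical, then after a small sprinkling two distant points are connected inside a box with a probability that is only polylogarithmically small. We also compare random interlacements with a model of polylogarithmic range.
\end{abstract}

\section{Introduction and results}

The subject of this paper is the vacant set $\cV^u$ of random interlacements near its critical level $u_*$. We give an explicit scale beyond which a level $u\ne u_*$ is recognizably subcritical or supercritical. To do so, we prove a quantitative finite size criterion for models of finite range, with a mild dependence on the range, and then transfer it to random interlacements by cutting the trajectories. We describe these results in turn.

\subsection{The correlation length}

Sznitman \cite{Szn} introduced random interlacements to describe the trace of a random walk on a large torus or cylinder. The set $\cV^u\subset\Z^d$, $d\ge3$, has an infinite component for $u<u_*$ and none for $u>u_*$, where $0<u_*<\infty$, see \cite{Szn,SS09}. Its correlations decay only like $|x|^{2-d}$.

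Sidoravicius and Sznitman \cite{SS10} proved that connection probabilities decay like a stretched exponential above a second threshold $u_{**}\ge u_*$. Popov and Teixeira \cite{PT} improved this to exponential decay, with a logarithmic correction for $d=3$, and stressed the question of whether $u_{**}=u_*$. Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira proved this equality, and a supercritical counterpart, in the three papers \cite{I,II,III}. Goswami, Rodriguez and Shulzhenko \cite{GRS} then obtained local uniqueness and sharp upper bounds on the truncated two-point function for all $u\neq u_*$.

These results concern a fixed level as the distance tends to infinity. They do not say at which distance the asymptotic behavior begins. For instance, for $d=3$ the decay rate in \cite{GRS} is of order $(u-u_*)^2|x|/\log|x|$, but only beyond an unspecified scale. That scale is the correlation length, and our main theorem bounds it.

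Below, $B_n=[-n,n]^d\cap\Z^d$, $\PP_u$ is the law of $\cV^u$, and
\[
\alpha=\frac1{16d^2}.
\]

\begin{theorem}\label{t:xi}
Let $d\ge3$. There is $\gamma_1=\gamma_1(d)$ such that the following holds for all $\eps\in(0,\frac12]$, with
\[
\xi=\xi(\eps)=\exp\big(\gamma_1\,\eps^{-1}\log^2(1/\eps)\big).
\]
\begin{itemize}
\item[(i)] If $u\ge u_*+\eps$, then for every integer $n\ge2$,
\[
\PP_u[0\lra\partial B_n]\le
\begin{cases}
2\exp(-n/\xi), & d\ge4,\\
2\exp\big(-n/(\xi\log^6n)\big), & d=3.
\end{cases}
\]
\item[(ii)] If $0\le u\le u_*-\eps$, then for every integer $N\ge\xi$, with probability at least $1-3/N$, the box $B_{N^\alpha}$ meets an infinite component of $\cV^u$, and a single component of $\cV^u\cap B_{4N}$ meets every translate of $B_{N^\alpha}$ contained in $B_N$.
\end{itemize}
\end{theorem}

Part (i) implies $u_*=u_{**}$. Apart from the definition of the model, the proof takes only two facts from the literature on interlacements: $0<u_*<\infty$, and the decoupling inequality of \cite{PT}.

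The closest earlier quantitative result concerns Bernoulli percolation. Duminil-Copin, Kozma and Tassion \cite{DKT} bounded its correlation length by $\exp(C|p-p_c|^{-2})$, using the Grimmett--Marstrand construction. The direct adaptation of that construction to a model of range $r$ needs scales exponentially large in $r$, at which our comparison with interlacements is no longer valid. We therefore take a different route.

\subsection{Long connections}

Consider a model whose range is a power of $\log N$. Talagrand's sharp threshold inequality says roughly that a sprinkling $\eps$ multiplies the odds of a connection at scale $N$ by $N^{c\eps}$. The classical lower bound for connecting two distant points in a box is $N^{-C}$, so this gain is not enough.

Proposition~\ref{p:long} supplies a much better starting point. If the model is not subcritical at scale $N$, then after a sprinkling of $2/\log N$ there are $a,b\in B_n$, with $n$ a power of $N$, such that
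\[
|a-b|\ge n(\log N)^{-C}\qquad\text{and}\qquad \bP[a\lra b\text{ in }B_n]\ge(\log N)^{-C}.
\]
This is the main new idea of the paper. Its proof applies the decision tree inequality of \cite{OSSS} twice, once from each end of a connection. That inequality was brought to sharpness problems in \cite{DRT}, and its two-function form was used in \cite{Hut}.

\subsection{Cutting the trajectories}

Proposition~\ref{p:cut} compares $\cV^u$ with the vacant set of a Poisson cloud of walks of at most $r$ steps. The sprinkling is $r^{-1/50}$ and the error is $\exp(-r^{1/100})$ per site. The cloud is a truncation of Bowen's finitary interlacements \cite{Bow}. Comparisons of this kind, based on gaps and overlaps between pieces of trajectories, were obtained by coupling in \cite{III}. We derive the bounds we need from one differential inequality.

\subsection{Plan of the paper}

Section~\ref{s:def} states the finite size criterion behind Theorem~\ref{t:xi}. Section~\ref{s:disc} contains the application to the torus and some open problems. Sections~\ref{s:long} and~\ref{s:glue} deal with models of finite range: the first produces long connections, and the second shows how to glue them. We prove the criterion in Section~\ref{s:proof} and deduce Theorem~\ref{t:xi} in Section~\ref{s:decay}. The comparison with finite range is proved in Section~\ref{s:cut}, which can be read on its own.

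\section{Definitions and the finite size criterion}\label{s:def}

The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line. The constants $\gamma_1,\gamma_2,\dots$ also depend only on $d$, but are fixed. ``Large'' means larger than such a constant.

We write $|x|$ for the maximum norm, $B_n(x)=x+B_n$, and, for integer $n$, $\partial B_n(x)=\{y:|y-x|=n\}$. Given a vacant set $V\subset\Z^d$, a nearest neighbor edge is \emph{open} if both its ends are in $V$. The \emph{clusters of} $\Lambda\subset\Z^d$ are the components of the graph formed by $\Lambda$ and its open edges. In particular a site outside $V$ is a cluster by itself. We write $A\lra A'$ in $\Lambda$ if a cluster of $\Lambda$ meets both sets, and omit $\Lambda$ when it is $\Z^d$. Let
\[
D(m,M)=\{\text{some cluster of $B_{4M}$ meets every box $B_m(x)\subset B_M$}\}.
\]
All these events are increasing in $V$.

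The capacity of a finite set $K$ is $\capa(K)=\sum_{x\in K}P_x[\text{no return to }K]$, where $P_x$ is the law of simple random walk. The law $\PP_u$ is characterized by
\begin{equation}\label{e:law}
\PP_u[K\subset V]=\exp(-u\capa(K))\quad\text{for all finite }K.
\end{equation}
It is stochastically decreasing in $u$, and $u_*=\inf\{u:\PP_u[0\lra\infty]=0\}$. By Theorem~1.1 of \cite{PT}, if $E_1,E_2$ are increasing events that depend on two boxes of radius $L$ at distance $s\ge1$ from each other, then for $0<u<v$,
\begin{equation}\label{e:PT}
\PP_v[E_1\cap E_2]\le\PP_u[E_1]\,\PP_u[E_2]+C(L+s)^d\exp\big(-c(v-u)^2s^{d-2}/v\big).
\end{equation}

Throughout the paper,
\[
\eps_N=\frac{(\log\log N)^2}{\log N}.
\]
Our main result turns a weak connectivity hypothesis at a single scale into percolation.

\begin{theorem}\label{t:main}
There is $\gamma_2$ such that the following holds for all large integers $N$ and all $u\in[u_*/2,2u_*]$. If
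\begin{equation}\label{e:hyp}
\PP_u[0\lra\partial B_N]\ge N^{-d},
\end{equation}
then, with $v=u-\gamma_2\eps_N$,
\[
\PP_v[D(N^\alpha,N)]\ge1-1/N\qquad\text{and}\qquad\PP_v[B_{N^\alpha}\lra\infty]\ge1-2/N.
\]
\end{theorem}

\section{An application to the torus, discussion, and open problems}\label{s:disc}

Let $\cV^u_N$ be the set of sites of $(\Z/N\Z)^d$ that simple random walk, started from a uniform point, has not visited by time $uN^d$. The study of its components began in \cite{BS}, and the fragmentation is known to occur at $u=u_*+o(1)$, see \cite{CT,I}. We can now bound the $o(1)$.

\begin{corollary}
There is $\gamma_3$ such that, with probability tending to one as $N\to\infty$,
\begin{itemize}
\item[(i)] for $u\ge u_*+\gamma_3\eps_N$, all components of $\cV^u_N$ have at most $N^{1/2}$ sites;
\item[(ii)] for $u\le u_*-\gamma_3\eps_N$, some component of $\cV^u_N$ has at least $N^{d-1/2}$ sites.
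\end{itemize}
\end{corollary}

\begin{proof}
We use the macroscopic coupling of \cite[Theorem~4.1]{CT} and \cite[Corollary~5.2]{PRS}, in the following weak form. Uniformly for $u$ in a compact subset of $(0,\infty)$, one can arrange that $\cV^{u+1/\log N}\subset\cV_N^u\subset\cV^{u-1/\log N}$ inside $B_{N/4}$, except with a probability that decays faster than any power of $N$.

Take $\gamma_3=16d\gamma_1$ and $\eps=\gamma_3\eps_N/2$, so that $\xi(\eps)\le N^{1/(8d)}$ for large $N$. By monotonicity we may assume $u=u_*\pm2\eps$. For (i), apply Theorem~\ref{t:xi}(i) with $n=\lfloor N^{1/(4d)}\rfloor$ and take a union bound over the sites of the torus. For (ii), apply Theorem~\ref{t:xi}(ii) at scale $\lfloor N/20\rfloor$. The resulting component meets $cN^{d(1-\alpha)}\ge N^{d-1/2}$ disjoint boxes.
\end{proof}

\begin{remark}
Let $u_N$ be the largest level at which \eqref{e:hyp} holds. The proof in Section~\ref{s:decay} shows that $|u_N-u_*|\le C\eps_N$. Thus $u_*$ is approximated, at an explicit rate, by quantities defined in finite boxes.
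\end{remark}

\begin{remark}
Our bound falls short of what is believed to be true. The correlation length is expected to diverge like a power of $|u-u_*|$, with exponent $2/(d-2)$ for $d\le6$, see \cite{Wei}. We do not obtain any power law. The exponential comes from Lemma~\ref{l:tal}, whose gain is only logarithmic.
\end{remark}

\begin{remark}
We also do not decide whether $\cV^{u_*}$ percolates. For Bernoulli percolation the analogous question was recently settled through an inequality conjectured in \cite{KN}; see \cite{Gou} for an account. We do not know a substitute for that inequality in the presence of long range correlations.
\end{remark}

\section{Long connections in models of finite range}\label{s:long}

From here to the end of Section~\ref{s:proof}, $N$ is a large integer and
\[
r=\lceil(\log N)^{200}\rceil.
\]
Let $\nu$ be a measure on nearest neighbor paths with at most $r$ steps. We assume that $\nu$ is invariant under all symmetries of $\Z^d$ and that the paths visiting $0$ have total mass at most $1$. No constant below depends on $\nu$.

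Under $\bP_v$, each path $w$ is present independently with probability $1-e^{-v\nu(w)}$, and $V$ is the set of sites not visited by a present path. We only consider levels $v\le8u_*$. Let $\omega_x$ be the set of present paths that start at $x$. The variables $\omega_x$ are independent and take finitely many values, and $\omega_x$ affects $V$ only inside $B_r(x)$. A function of $\omega$ is called \emph{increasing} if removing paths does not decrease it. By Harris' inequality, increasing functions are positively correlated.

For a function $F$ of finitely many $\omega_x$, let $F^K$ be its value after the variables $(\omega_x)_{x\in K}$ are independently resampled. We set
\[
I_x(F)=\bE_v|F-F^{\{x\}}|,\qquad I(F)=\sum_xI_x(F).
\]
Resampling one variable at a time gives
\begin{equation}\label{e:sub}
\bE_v|F-F^K|\le\sum_{x\in K}I_x(F).
\end{equation}

We need the two-function inequality of O'Donnell, Saks, Schramm and Servedio \cite[Theorem~3.2]{OSSS}, which holds on any finite product probability space. Suppose that $f\in\{0,1\}$ is computed by an algorithm that reveals the variables one by one and reveals $\omega_x$ with probability $\delta_x$. Then for every $F$ with values in $[0,1]$,
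\begin{equation}\label{e:osss}
\Cov(f,F)\le\sum_x\delta_xI_x(F).
\end{equation}

The second part of the next lemma will replace all local surgery on paths.

\begin{lemma}\label{l:basic}
Let $F$ and $G$ be increasing functions of finitely many $\omega_x$.
\begin{itemize}
\item[(i)] $I(F)\le-C\frac{d}{dv}\bE_vF$.
\item[(ii)] Suppose that $F=G$ on an event $E$ determined by $(\omega_x)_{x\in K}$. If $E$ is increasing, then
\[
\bP_v[E]\;\bE_v[G-F]\le\sum_{x\in K}I_x(F).
\]
If $E$ is decreasing, the same holds with $F-G$ in place of $G-F$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\Delta_x=\sum_{w:\,w_0=x}\nu(w)\big(F(\omega)-F(\omega\cup\{w\})\big)\ge0$. Russo's formula reads $-\frac d{dv}\bE_vF=\sum_x\bE_v\Delta_x$. Let $F^\varnothing\ge F$ be the value of $F$ when $\omega_x$ is emptied, so that $I_x(F)\le2\bE_v[F^\varnothing-F]$. Now raise the level of $\omega_x$ alone from $0$ to $v$. At each intermediate level, the law of $\omega_x$ has density at most $e^v$ with respect to its law at level $v$. Hence $\bE_v[F^\varnothing-F]\le ve^v\,\bE_v\Delta_x$.

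(ii) If $E$ is increasing, Harris' inequality gives $\bP_v[E]\,\bE_vG\le\bE_v[1_EG]=\bE_v[1_EF]$. Since $F^K$ is independent of $E$, we also have $\bP_v[E]\,\bE_vF=\bE_v[1_EF^K]$. Subtract and use \eqref{e:sub}. The decreasing case is symmetric.
\end{proof}

Until the end of the proof of Theorem~\ref{t:finite}, we fix $u\in[u_*/4,4u_*]$ such that
\begin{equation}\label{e:H}
\bP_u[0\lra\partial B_N]\ge N^{-2d}.
\end{equation}
We start with the classical polynomial bounds; compare \cite{Cerf}.

\begin{lemma}\label{l:poly}
For $v\le u$ and every integer $m\in[r,\sqrt N]$, we have $\bP_v[0\lra\partial B_m]\ge cm^{1-d}$ and
\begin{equation}\label{e:two}
\bP_v[a\lra b\text{ in }B_{2m}]\ge m^{-4d^2}\quad\text{for all }a,b\in B_m.
\end{equation}
\end{lemma}

\begin{proof}
We may take $v=u$. Write $\pi(m)=\bP_u[0\lra\partial B_m]$ and $k=\lceil N/(5m)\rceil-1$. On an open path from $x_0=0$ to $\partial B_N$, let $x_{i+1}$ be the last point in $B_{5m}(x_i)$, for $i<k$. Then $|x_{i+1}-x_i|=5m$, and $|x_i-x_j|\ge5m$ for $i\ne j$. For a fixed sequence with these properties, the events $\{x_i\lra\partial B_m(x_i)\}$ are independent. Thus $\pi(N)\le(|\partial B_{5m}|\,\pi(m))^k$, and \eqref{e:H} forces $|\partial B_{5m}|\,\pi(m)\ge1/2$.

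By symmetry, for each $1\le j\le m$ there is then a point $z\in\partial B_j$ with $z_1=j$ and $\bP_u[0\lra z\text{ in }B_j]\ge cm^{2-2d}$. Reflecting in the hyperplane $\{y_1=j\}$ and using Harris' inequality, we get
\[
\bP_u[0\lra2je_1\text{ in }B_j\cup B_j(2je_1)]\ge cm^{4-4d}.
\]
A single edge is open with probability at least $e^{-2u}$. Changing the coordinates of $a$ into those of $b$ one at a time gives \eqref{e:two}.
\end{proof}

We now improve \eqref{e:two} from polynomial to polylogarithmic, for one pair of points.

\begin{proposition}\label{p:long}
Let $n=\lfloor N^{\alpha/2}\rfloor$. There are $a,b\in B_n$ with $|a-b|\ge n/r$ and
\[
\bP_{u-2/\log N}[a\lra b\text{ in }B_n]\ge r^{-4d}.
\]
\end{proposition}

\begin{proof}
All connections in this proof are inside $B_n$. Put $\sigma=1/\log N$ and suppose the claim is false. Then
\begin{equation}\label{e:contra}
\bP_v[a\lra b]\le r^{-4d}\quad\text{whenever }|a-b|\ge n/r\text{ and }v\ge u-2\sigma.
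\end{equation}
Let $k=\lceil\log^3N\rceil$ and $s=\lfloor n/k\rfloor$, so that $s-2r-1\ge n/r$. For $1\le i\le k$, split $\Z^d$ into
\[
L_i=\{y_1\le(i-1)s\},\qquad S_i=\{(i-1)s<y_1\le is\},\qquad R_i=\{y_1>is\}.
\]
Let $\mathcal F_i$ be the $\sigma$-algebra generated by $(\omega_y)_{y\in L_i}$. For $z\in Z_i=\{z\in B_n:z_1\ge is-r\}$, let
\[
h_z=\bP_v[0\lra z\mid\mathcal F_i].
\]
Note that the usual exploration of a cluster reveals $\omega_y$ only if the cluster meets $B_{r+1}(y)$.

\smallskip\noindent\emph{Step 1: exploring from $z$.} We claim that for all $i$ and all $v\in[u-\sigma,u]$,
\begin{equation}\label{e:unpred}
\bP_v\Big[\max_{z\in Z_i}h_z>r^{-2d}\Big]\le N^{-3}.
\end{equation}
Fix $z\in Z_i$ and let $\mu_j(v)=\bE_v[h_z^j]$. The function $h_z$ is increasing, and for fixed $\omega$ it is nonincreasing in $v$. So $\mu_j$ is nonincreasing, and Lemma~\ref{l:basic}(i) gives $I(h_z^j)\le-C\mu_j'(v)$.

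We compute $1_{\{0\lra z\}}$ by exploring the cluster of $z$. By \eqref{e:contra}, this reveals $\omega_y$, for $y\in L_i$, with probability at most $Cr^{-3d}$. The function $h_z^j$ depends on these variables only, and $\bP_v[0\lra z]\le r^{-4d}$. Therefore \eqref{e:osss} yields, for $v\in[u-2\sigma,u]$,
\[
\mu_{j+1}(v)=\bE_v[1_{\{0\lra z\}}h_z^j]\le r^{-4d}\mu_j(v)+Cr^{-3d}I(h_z^j)\le Cr^{-3d}\big(\mu_j(v)-\mu_j'(v)\big).
\]
Let $J=\lceil4\log N\rceil$ and $\tau=\sigma/J$. Integrating over $[v-\tau,v]\subset[u-2\sigma,u]$, we obtain
\[
\mu_{j+1}(v)\le Cr^{-3d}\tau^{-1}\mu_j(v-\tau)\le e^{-1}r^{-2d}\mu_j(v-\tau).
\]
Since $\mu_0=1$, it follows that $\mu_J(v)\le e^{-J}r^{-2dJ}$ for $v\in[u-\sigma,u]$. Markov's inequality and $|B_n|\le N$ give \eqref{e:unpred}.

\smallskip\noindent\emph{Step 2: exploring from $0$.} By Lemma~\ref{l:poly} and symmetry, there is $x\in B_n$ with $x_1=n$ such that $f=1_{\{0\lra x\}}$ satisfies $\bE_uf\ge cn^{2-2d}\ge1/N$. Fix $v\in[u-\sigma,u]$ and choose $i$ with $\sum_{y\in S_i}I_y(f)\le I(f)/k$. Let $\phi=\bE_v[f\mid\omega_y,\ y\notin S_i]$. By \eqref{e:sub},
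\begin{equation}\label{e:slab}
\bE_vf-\bE_v\phi^2=\tfrac12\bE_v|f-f^{S_i}|\le I(f)/k.
\end{equation}

Now condition on $\mathcal F_i$ and compute $f$ by exploring the cluster of $0$. Outside the event in \eqref{e:unpred}, this reveals $\omega_y$, for $y\in R_i$, with conditional probability at most $Cr^{-d}$. As $\phi$ does not depend on the variables in $S_i$, the conditional version of \eqref{e:osss} gives there
\[
\bE_v[\phi^2\mid\mathcal F_i]-h_x^2=\Cov(f,\phi\mid\mathcal F_i)\le Cr^{-d}\sum_{y\in R_i}\bE_v\big[|\phi-\phi^{\{y\}}|\;\big|\;\mathcal F_i\big].
\]
There we also have $h_x^2\le r^{-2d}h_x$, because $x\in Z_i$. By Jensen's inequality $I_y(\phi)\le I_y(f)$, so
\[
\bE_v\phi^2\le r^{-2d}\,\bE_vf+Cr^{-d}I(f)+N^{-3}.
\]
Together with \eqref{e:slab} and $\bE_vf\ge1/N$, this gives $I(f)\ge\frac k4\bE_vf$. By Lemma~\ref{l:basic}(i), $-\frac d{dv}\log\bE_vf\ge ck$ on $[u-\sigma,u]$. Hence $\bE_{u-\sigma}f\ge N^{-1}\exp(c\log^2N)>1$, a contradiction.
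\end{proof}

\section{Gluing of clusters}\label{s:glue}

Let $F$ be a function of the partition of a finite set $\Lambda$ into clusters, which does not decrease when two clusters are merged. Let $F^{ab}$ be its value after adding an edge between $a$ and $b$. Suppose that $v\le u$, that $m\in[r,\sqrt N]$ is an integer, that $a,b\in B_m(x)$, and that $B_{2m}(x)\subset\Lambda$. Then $F^{ab}=F$ on $\{a\lra b\text{ in }B_{2m}(x)\}$, so Lemma~\ref{l:basic}(ii) and \eqref{e:two} give
\begin{equation}\label{e:edge}
\bE_v[F^{ab}-F]\le m^{4d^2}\sum_{y\in B_{3m}(x)}I_y(F).
\end{equation}

The first consequence is a two-arm bound in the spirit of \cite{AKN,Cerf}. Let $T(m,M)$ be the event that at least two clusters of $B_{2M}$ meet both $B_m$ and $\partial B_{2M}$.

\begin{lemma}\label{l:arms}
Let $v\in[u/2,u]$, and let $m\in[r,\sqrt N]$ and $M\ge4m$ be integers. There is $v'\in[v-1/m,v]$ with $\bP_{v'}[T(m,M)]\le m^{6d^2}/M$.
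\end{lemma}

\begin{proof}
Let $-F$ be the number of clusters of $B_M$ that meet $\partial B_M$. If the translate of $T(m,M)$ by $x\in B_{M/2}$ occurs, then $F^{ab}-F=1$ for some $a,b\in B_m(x)$. Summing \eqref{e:edge} over $x$, $a$ and $b$, we get
\[
|B_{M/2}|\,\bP_{v'}[T(m,M)]\le Cm^{4d^2+3d}I(F)
\]
at every level $v'\le u$. Since $|F|\le CM^{d-1}$, Lemma~\ref{l:basic}(i) shows that $I(F)\le CmM^{d-1}$ for some $v'\in[v-1/m,v]$.
\end{proof}

Likely connections between small boxes can therefore be chained, as in \cite{CMT}.

\begin{proposition}\label{p:crit}
There is $\gamma_4>0$ with the following property. Let $v\in[u/2,u]$, let $m\in[r,\sqrt N]$ and $\ell,K\ge1$ be integers, and suppose that $m^{6d^2}/\ell\le\delta\le\gamma_4K^{-2}$. If
\begin{equation}\label{e:crit}
\bP_v[B_m\lra B_m(\ell e_1)\text{ in }B_{K\ell}]\ge1-\delta,
\end{equation}
then $\bP_{v-1/m}[B_R\nlra\infty]\le C\exp(-cR/(K\ell))$ for all $R\ge1$.
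\end{proposition}

\begin{proof}
Take $M=\lfloor\ell/4\rfloor$ and work at the level $v'$ of Lemma~\ref{l:arms}. Identify $\Z^2$ with a coordinate plane. Call $i\in\Z^2$ good if the translate of $T(m,M)$ by $\ell i$ does not occur, and $B_m(\ell i)\lra B_m(\ell i')$ in $B_{K\ell}(\ell i)$ for each of the four neighbors $i'$ of $i$. A site is bad with probability at most $9\delta$. At a good site, exactly one cluster of $B_{2M}(\ell i)$ joins $B_m(\ell i)$ to $\partial B_{2M}(\ell i)$. These clusters are connected to each other for neighboring good sites.

Call $j\in\Z^2$ very good if all sites of $Kj+[0,K)^2$ are good. This fails with probability at most $9\gamma_4$, and it depends only on the $\omega_y$ with $|y-K\ell j|\le3K\ell$. Suppose that $R\ge CK\ell$ and $B_R\nlra\infty$. Then the origin is surrounded by a $*$-connected circuit, of length at least $cR/(K\ell)$, of sites that are not very good. For small $\gamma_4$, the Peierls argument gives the claim.
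\end{proof}

The second consequence of \eqref{e:edge} is that all crossing clusters merge under sprinkling, provided every small box is connected far away. The merging argument is due to Benjamini and Tassion \cite{BT}; see also \cite{DGRS,II}.

\begin{proposition}\label{p:merge}
Let $v\in[u/2,u]$, let $m\in[r,\sqrt N/3]$ and $M\ge m^{16d^2}$ be integers, and put
\[
\zeta=|B_{2M}|\,\bP_v[B_m\nlra\partial B_{6M}]+\exp(-M^{1/4}).
\]
Then $\bP_{v-1/m}[D(m,M)]\ge1-\zeta$. Moreover, for $A\subset B_M$ and integers $R\ge4M$,
\begin{equation}\label{e:merge}
\bP_{v-1/m}[A\lra\partial B_R]\ge\bP_v[A\lra\partial B_{3M},\ B_M\lra\partial B_R]-\zeta.
\end{equation}
\end{proposition}

\begin{proof}
Independently of everything else, join each pair $a,b\in B_{3M}$ with $0<|a-b|\le3m$ by an \emph{extra edge} with probability $1-e^{-t}$. Let $F$ be the indicator of $D(m,M)$, or of $\{A\lra\partial B_R\text{ in }B_R\}$, computed with the extra edges, and let $\Phi(v,t)$ be its mean. We apply \eqref{e:edge}, with $3m$ in place of $m$, and Lemma~\ref{l:basic}(i), both conditionally on the extra edges. This gives
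\[
\partial_t\Phi=\sum_{\{a,b\}}\bE[F^{ab}-F]\le-Cm^{4d^2+2d}\,\partial_v\Phi.
\]
Hence $\Phi(v,t)\le\Phi(v-1/m,0)$ for $t=(3m)^{-6d^2}$. We fix this value of $t$ and work at level $v$.

Call a cluster of $B_{3M}$, without extra edges, an \emph{arm} if it meets $\partial B_{3M}$. Condition on a configuration $\omega$ in which every box $B_m(x)$, $x\in B_{2M}$, meets an arm. The other configurations are accounted for by the first term of $\zeta$. It remains to show that the extra edges join all the arms that meet $B_M$, except with probability $\exp(-M^{1/4})$.

Let $J=\lceil d\log_2M\rceil$ and $n_j=2M-j\lfloor M/J\rfloor$ for $0\le j\le J$. At first each arm forms its own class. In round $j$ we merge the classes joined by an extra edge with both ends in $B_{n_{j-1}}\setminus B_{n_j}$. Let $U_j$ be the number of classes that meet $B_{n_j}$ after round $j$. Clearly $U_0\le2^J$.

Suppose that at least two classes meet $B_{n_j}$ before round $j$. Let $\mathcal C$ be one of them, and let $\mathcal C'$ be the union of all other classes. For $n_j+m<s\le n_{j-1}-m$, the connected set $\partial B_s$ meets both $\mathcal C$ and $\mathcal C'$, and each of its points is within distance $m$ of $\mathcal C\cup\mathcal C'$. So there are $a\in\mathcal C$ and $b\in\mathcal C'$, both within distance $m$ of $\partial B_s$, with $|a-b|\le2m+1$. Values of $s$ spaced by $3m$ give $cM/(m\log M)$ distinct such pairs, none of which was examined in earlier rounds.

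Thus $\mathcal C$ merges with another class meeting $B_{n_{j-1}}$, except with conditional probability $\exp(-ctM/(m\log M))\le\exp(-M^{1/2})$. If this happens for every such $\mathcal C$, then $U_j\le U_{j-1}/2$. By a union bound, except with probability $JM^d\exp(-M^{1/2})$, we have $U_j\le\max(1,U_{j-1}/2)$ for all $j$. In that case $U_J\le1$, as required.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

\subsection{Models of finite range}

The variables $\omega_x$ have very small atoms, so we need a form of Talagrand's inequality that does not depend on their size. The following one is due to Keller \cite{Kel} and builds on \cite{BKKKL}. We include its short proof. Let $\psi(t)=t\log(e/t)$.

\begin{lemma}\label{l:tal}
Let $f\in\{0,1\}$ be a function of finitely many $\omega_x$. Let $p_x$ be its conditional mean given all variables except $\omega_x$, and let $H_x=\bE\,\psi(\min(p_x,1-p_x))$. Then
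\[
\sum_xH_x\ge c\Var(f)\log\big(c/\max_xH_x\big).
\]
\end{lemma}

\begin{proof}
Write each $\omega_x$ as a function of a uniform variable on $[0,1]$. Compress the set $\{f=1\}$ in the direction $x$, that is, replace each fiber by the interval $[0,p_x]$. This preserves $\bE f$ and $H_x$, as well as any monotonicity in other directions.

It also does not increase $H_y$ for $y\ne x$. To see this, fix the remaining coordinates. Then $p_x$ is a function of the $y$-th coordinate $t$, and $p_y$ is a function of the $x$-th coordinate. Let $p_y^*$ be the latter function after compression. For $S\subset[0,1]$ of measure $\sigma$,
\[
\int_Sp_y\le\int_0^1\min(p_x(t),\sigma)\,dt=\int_0^\sigma p_y^*,
\]
with equality for $\sigma=1$. So $p_y^*$ majorizes $p_y$. The assertion follows because $p\mapsto\psi(\min(p,1-p))$ is concave.

We may thus assume that all fibers are intervals $[0,p_x]$. On such a fiber, flipping the $i$-th binary digit changes $f$ with probability at most $2\min(p_x,1-p_x,2^{-i})$. So the influences of the digits of the $x$-th coordinate add up to at most $CH_x$. Now apply Talagrand's inequality for independent fair bits \cite{Tal}: the sum of the influences is at least $c\Var(f)\log(1/\eta)$, where $\eta$ is the largest influence.
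\end{proof}

\begin{theorem}\label{t:finite}
There is $\gamma_5$ such that \eqref{e:H} implies
\[
\bP_{u-\gamma_5\eps_N}[B_{N^\alpha}\nlra\infty]\le\exp(-N^{\alpha/3}).
\]
\end{theorem}

\begin{proof}
Let $u'=u-2/\log N$ and $u''=u'-\Gamma\eps_N$, where $\Gamma=\Gamma(d)$ will be chosen below. We prove the claim with $\gamma_5=\Gamma+1$. Put $M=r^{16d^2}$. As in \cite{DGRS}, we distinguish two cases according to the cost of a disconnection.

\smallskip\noindent\emph{Case 1: $\bP_{u''}[B_r\nlra\partial B_{6M}]<M^{-2d}$.} By Proposition~\ref{p:merge}, $\bP_{u''-1/r}[D(r,M)]\ge1-1/r$. So \eqref{e:crit} holds at level $u''-1/r$ with $m=r$, $\ell=\lceil M/2\rceil$, $K=8$ and $\delta=1/r$. Proposition~\ref{p:crit} gives the claim.

\smallskip\noindent\emph{Case 2: $\bP_v[B_r\nlra\partial B_{6M}]\ge M^{-2d}$ for all $v\ge u''$.} Take $n,a,b$ from Proposition~\ref{p:long}, and let $\ell=2|a-b|\in[2n/r,4n]$. By symmetry, a reflection and Harris' inequality,
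\begin{equation}\label{e:start}
\bP_{u'}[0\lra\ell e_1\text{ in }B_{6n}]\ge r^{-8d}.
\end{equation}
Let $m=\lfloor n^{1/(20d^2)}\rfloor$ and $s=\lfloor\sqrt m\rfloor$. For $0\le j\le m$, let $f_j$ be the indicator of $\{B_j\lra B_j(\ell e_1)\text{ in }B_{6n+j}\}$. These functions increase with $j$.

We first make all influences small, by a device from \cite{DKT}. The sum of $\bE_v[f_{j+s}-f_{j-s}]$ over $j=s,3s,5s,\dots$ with $j\le m-s$ is at most $1$. So for one such $j$,
\begin{equation}\label{e:stable}
\bE_v[f_{j+s}-f_{j-s}]\le C/s
\end{equation}
for a set of levels $v$ that fills at least half of $[u'',u']$. Fix this $j$ and such a level $v$, and write $f=f_j$. We claim that
\begin{equation}\label{e:thr}
I(f)\ge c\,\frac{\log N}{\log\log N}\Var(f).
\end{equation}
We may assume that $I(f)\le\log N$. The translates of $f$ by vectors of $B_s$ lie between $f_{j-s}$ and $f_{j+s}$. By \eqref{e:stable}, $|I_x(f)-I_y(f)|\le C/s$ whenever $|x-y|\le s$. Hence $I_x(f)\le C/s+I(f)/|B_s|\le N^{-c}$ for all $x$. Since $\bE_v\min(p_x,1-p_x)\le I_x(f)$, Jensen's inequality gives $H_x\le\psi(N^{-c})$. Lemma~\ref{l:tal} now yields
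\begin{equation}\label{e:Hlow}
\sum_xH_x\ge c\Var(f)\log N.
\end{equation}

Next we compare $\sum_xH_x$ with $I(f)$. Let $f^\varnothing$ be the value of $f$ when $\omega_x$ is emptied. Let $f^-$ be the indicator that the connection is realized by a path avoiding $B_r(x)$. If $0<p_x<1$, then $f^\varnothing=1$ and $f^-=0$. A resampled $\omega_x$ is empty with probability at least $e^{-v}$, so $\bE_v[f^\varnothing-f]\le CI_x(f)$. The boxes $B_j$ and $B_j(\ell e_1)$ are more than $12M$ apart, so $f=f^-$ on the decreasing event $\{B_r(x)\nlra\partial B_{6M}(x)\}$. By Lemma~\ref{l:basic}(ii),
\[
\bE_v[f-f^-]\le M^{2d}\sum_{y\in B_{7M}(x)}I_y(f).
\]
Therefore $\sum_x\bP_v[0<p_x<1]\le CM^{3d}I(f)$. For every $\theta>0$ we have $\psi(t)\le t\log(1/\theta)+\theta1_{\{t>0\}}$. Taking $\theta=M^{-3d}$, we get
\[
\sum_xH_x\le(3d\log M+C)\,I(f)\le C\,I(f)\log\log N.
\]
With \eqref{e:Hlow}, this proves \eqref{e:thr}.

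By \eqref{e:thr} and Lemma~\ref{l:basic}(i), the quantity $\log\big(\bE_vf/(1-\bE_vf)\big)$ increases by at least $c\,\Gamma\log\log N$ as $v$ goes from $u'$ down to $u''$. By \eqref{e:start}, it starts above $-8d\log r$. Since $\log r\le C\log\log N$, we can choose $\Gamma$ so that $\bE_{u''}f\ge1-r^{-3}$. Then \eqref{e:crit} holds at level $u''$ with the present $m$ and $\ell$, and with $K=4r$ and $\delta=r^{-3}$. The other conditions of Proposition~\ref{p:crit} hold for large $N$, and $K\ell\le16rN^{\alpha/2}$. The claim follows.
\end{proof}

\subsection{Back to random interlacements}

For $\lambda\in(0,1)$ and a nearest neighbor path $w$ with $|w|\ge0$ steps, set
\beg{equation}
\end{document}
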